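\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Bry}{\operatorname{Bry}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\av}[1]{\big[\!\big[ #1 \big]\!\big]}

\begin{document}

\title[Ancient solutions with dominant linear mode]{Uniqueness of ancient solutions to Ricci flow with dominant linear mode}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ancient Ricci flows of bounded curvature which are asymptotic to $\R^k \times S^{n-k}$ and have dominant linear mode in the sense of Bamler and Lai. No sign condition is imposed on the curvature. If $n-k \geq 6$, we prove that such a flow is the product of the Bryant soliton with $\R^{k-1}$. For the remaining cylinders, we show that any other example would give rise to a new steady gradient soliton.
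\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Singularities of the Ricci flow are modeled on ancient solutions. In dimension three, the noncollapsed ones are known. By work of Brendle \cite{B} and Brendle, Daskalopoulos, and \v Se\v sum \cite{BDS}, the nonflat examples are covered by the sphere, the cylinder, the Bryant soliton, or Perelman's solution. These results were extended to higher dimensions in \cite{BN} and \cite{BDNS} under positivity assumptions on the curvature. Positivity is automatic in dimension three, but is not available at a general singularity in higher dimensions. One would like to replace it by an assumption on the tangent flow.

Following Bamler and Lai \cite{BL}, we call an ancient solution $(M^n,g(t))$ asymptotically $(n,k)$-cylindrical if $(M,|t|^{-1}g(t),x)$ converges to $\R^k \times S^{n-k}$ as $t \to -\infty$ for some point $x$. Here $1 \leq k \leq n-2$. It is shown in \cite{BL} that, unless the solution is a cylinder, its leading deviation from the cylinder is either linear or quadratic on $\R^k$. In the first case the linear mode is said to be dominant, and the following holds.

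\begin{theorem}[Bamler--Lai \cite{BL}]
\label{BL}
Let $(M,g(t))$ be a complete ancient solution with bounded curvature on compact time intervals, which is asymptotically $(n,k)$-cylindrical with dominant linear mode. Let $g'(t)$ be the Ricci flow on $\Bry^{n-k+1} \times \R^{k-1}$, and let $d_t$ denote the distance from $\{\text{tip}\} \times \R^{k-1}$. After a parabolic rescaling, there are a constant $Y_0$ and embeddings $\psi_t: \{d_t > Y_0\} \to M$, agreeing on their common domains, such that
\[|\nabla^l(\psi_t^*g(t)-g'(t))| \leq C_l \, e^{-c_l d_t}\]
for all $l \geq 0$ and all $t$.
\end{theorem}

The theorem says nothing about the complement of the image of $\psi_t$, which we call the core. If the curvature operator is nonnegative, Bamler and Lai prove that the solution is isometric to $\Bry^{n-k+1} \times \R^{k-1}$. They identify the lack of a comparison principle as the obstacle in general. Our main result removes the sign condition when the sphere has dimension at least six.

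\begin{theorem}
\label{main}
Let $(M,g(t))$, $t \in (-\infty,0]$, be a complete connected ancient solution with bounded curvature, which is asymptotically $(n,k)$-cylindrical with dominant linear mode. If $n-k \geq 6$, then $(M,g(t))$ is isometric to $\Bry^{n-k+1} \times \R^{k-1}$ up to scaling.
\end{theorem}

There is no restriction on $k$ or on the topology of the core. For all cylinders, we reduce the problem to an elliptic one.

\begin{theorem}
\label{reduction}
Let $(M,g(t))$ be as in Theorem \ref{main}, but assume only that $n-k \geq 2$. Suppose that it is not homothetic to $\Bry^{n-k+1} \times \R^{k-1}$. Then some pointed limit of $(M,g(t_j))$, with $t_j \to -\infty$, is a steady gradient soliton which has the asymptotics in Theorem \ref{BL} and is not homothetic to $\Bry^{n-k+1} \times \R^{k-1}$.
\end{theorem}

These results fall short of a full classification. We have not been able to rule out such solitons for $2 \leq n-k \leq 5$. We need a curvature bound which is uniform as $t \to -\infty$, and we do not treat the quadratic mode.

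For $k=1$, Chan and Lai \cite{CL} used the positive mass theorem to prove uniqueness of the Bryant soliton among asymptotically cylindrical steady gradient solitons, without a sign condition. For mean curvature flow, the analogue of Theorem \ref{main} is due to Choi, Haslhofer, Hershkovits, and White \cite{CHHW} for $k=1$, and to Bamler and Lai \cite{BLM} in general.

The paper is organized as follows. In Section \ref{bryant}, we prove some inequalities for the Bryant soliton. In Section \ref{structure}, we show that the core has bounded thickness. In Section \ref{map}, we construct a $1$-Lipschitz map $\Phi: M \to \Bry \times \R^{k-1}$ of degree one which evolves by harmonic map heat flow. This rests on the observation of Lee and Tam \cite{LT} that the Lipschitz bound is preserved when the target is a Ricci flow of nonnegative sectional curvature. It shows that $M$ is at least as large as the model.

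The main task is to show that $M$ is not larger. In Section \ref{integral}, we compare two expressions for the excess weighted volume far from the core. One comes from the degree of $\Phi$, and the other from Bochner's formula. They are compatible only if the flow is a steady soliton on average, which gives Theorem \ref{reduction}. They also force an expression which is quadratic in the defect of $\Phi$ to have nonpositive average. In Section \ref{pointwise}, we show that this expression is positive up to a divergence if $n-k \geq 6$. No smallness is needed, since the singular values of $d\Phi$ lie in $[0,1]$.

Throughout, we write $m=n-k$, $N=m+1$, and $\Box = \partial_t-\Delta$. The letters $C$ and $c$ denote positive constants which may depend on the solution.

\section{Estimates for the Bryant soliton}
\label{bryant}

Let $(\Bry^N,\bar g,f)$ be the Bryant soliton \cite{Br}, normalized so that $\nabla^2 f = \overline{\Ric}$, $\bar R+|\nabla f|^2=1$, and $f=0$ at the tip. It has positive sectional curvature. We regard radial functions as functions of $f$, and a prime denotes $\frac{d}{df}$. Let $\rho$ and $\alpha$ be the radial and tangential eigenvalues of $\overline{\Ric}$, and let $r$ be the radius of the spheres of symmetry. We put
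\[W = 1-\bar R, \qquad \cA G = -G'-WG'' = -\Delta G-\langle \nabla f,\nabla G\rangle.\]
The standard soliton identities read $\bar R = \rho+m\alpha$, $\bar R'=-2\rho$, and $\cA \bar R = 2|\overline{\Ric}|^2$. The last one is equivalent to
\begin{equation}
\label{ode}
W\rho' = |\overline{\Ric}|^2-\rho = -\rho W+m\alpha(\alpha-\rho).
\end{equation}
As $f \to \infty$, we have $2f\alpha \to 1$ and $(r^2)' = 2(m-1)+O(f^{-1})$.

\begin{lemma}
\label{rho}
We have $\rho'<0$ and $\frac{1}{N}\bar R^2 \leq \rho \leq \alpha$. If $m \geq 6$, then $\rho \leq \frac{9}{8m}\bar R^2$.
\end{lemma}

\textbf{Proof.}
Differentiating (\ref{ode}) gives $W\rho'' = -(1+2\alpha)\rho'-4\alpha\rho$. Thus $\rho'<0$ at the tip, and $\rho'$ cannot have a first zero. By (\ref{ode}), $\rho \geq |\overline{\Ric}|^2 \geq \frac{1}{N}\bar R^2$. Next,
\[(\alpha-\rho)' = \tfrac{m-1}{m}\rho-N\alpha W^{-1}(\alpha-\rho).\]
Hence $\alpha-\rho$ is increasing wherever it is negative. As it vanishes at the tip, it is nonnegative.

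Finally, let $v = \rho-\frac{9}{8m}\bar R^2$, which is negative at the tip. At a zero of $v$, (\ref{ode}) gives
\[-m^2\bar R^{-2}Wv' = \tfrac{m}{8}-\tfrac{45}{16}\bar R+\tfrac{81}{64}(3-\tfrac1m)\bar R^2 > \tfrac34-3\bar R+3\bar R^2 \geq 0\]
if $m \geq 6$. So $v$ has no first zero. \\

For a symmetric tensor $B$, let $\overline{\Rm}(B)_{ij} = \bar R_{ipjq}B^{pq}$, so that $\overline{\Rm}(I)=\overline{\Ric}$. We write $\overline{\Rm}(B,B) = \langle \overline{\Rm}(B),B\rangle$.

\begin{corollary}
\label{curv}
Let $m \geq 6$, $B \geq 0$, and $b = \frac1N \tr B$. Then
\[\langle \overline{\Ric},B\rangle \leq N\alpha b \leq (1-\tfrac56 W)\,b, \qquad \overline{\Rm}(B,B) \leq (1-\tfrac{23}{36}W)\,b^2.\]
\end{corollary}

\textbf{Proof.}
The curvature tensor is the sum of a constant curvature tensor on $\R^N$ with Ricci curvature $\rho$ and one on the tangential $\R^m$ with Ricci curvature $\alpha-\rho$. Therefore
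\[\overline{\Rm}(B,B) \leq \Big(\frac{\rho}{N}+\frac{\alpha-\rho}{m}\Big)(\tr B)^2 = \Big(N\alpha+\frac Nm(\alpha-\rho)\Big)b^2.\]
Lemma \ref{rho} gives $N\alpha \leq \bar R(1+\frac Wm)$ and $\alpha-\rho \leq \frac1m \bar RW$. Now use $\bar R = 1-W$, $\frac1m \leq \frac16$, and $\frac{N}{m^2} \leq \frac{7}{36}$. \\

\begin{proposition}
\label{kappa}
Let $m \geq 6$ and $\kappa = \frac13\bar R(1+\frac15\bar R)$. Then
\[\kappa \geq 2\alpha, \qquad \cA\kappa \geq 2\alpha\kappa, \qquad 0 \leq -\tfrac N2\kappa' \leq \tfrac76\kappa, \qquad \kappa'' \geq 0.\]
Moreover, $\frac25 W \leq \frac25-\kappa \leq \frac{7}{15}W$.
\end{proposition}

\textbf{Proof.}
All statements but the second follow directly from the definition and Lemma \ref{rho}. For the second, write $\rho = x\bar R$. Then $x \leq \frac1N$ and $x \leq \frac{9}{8m}\bar R \leq \frac{3}{16}\bar R$. Using $\alpha\bar R-|\overline{\Ric}|^2 = \rho(\alpha-\rho)$, we compute
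\begin{align*}
\frac{15m}{2\bar R^3}(\cA\kappa-2\alpha\kappa)
&= 1-2x+Nx^2-\Big(\frac{5x}{\bar R}+x\Big)(1-Nx)-\frac{4mx}{\bar R}\,xW \\
&\geq 1-2x+Nx^2-(\tfrac{15}{16}+x)(1-Nx)-\tfrac92 x(1-\bar R) \\
&\geq \tfrac{1}{16}-x\,(\tfrac{15}{16}-\tfrac92\bar R).
\end{align*}
The last expression is positive because $0 \leq x \leq \frac{3}{16}\bar R$.

\section{Structure of ancient solutions with dominant linear mode}
\label{structure}

From now on, $(M,g(t))$ is complete and connected, has bounded curvature, and satisfies the conclusion of Theorem \ref{BL}. Until Section \ref{pointwise} we only assume $m \geq 2$.

We use $\psi_t$ to transfer two functions from the model to $M$: the time-$t$ soliton potential, denoted by $z$, and the Euclidean coordinate, denoted by $\xi$. Up to errors $O(e^{-cz})$, we have $\Box z=-1$, $|\nabla z| \leq 1$, and $\Box\xi=0$. We fix a large number $z_0$, call $\{z \geq z_0\}$ the exterior, and set $z=z_0$ on the rest of $M$. Then $z$ is $2$-Lipschitz on $M$.

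Let $\nu_\tau = K(x,t;\cdot,t-\tau)\,d\mathrm{vol}$ be the conjugate heat kernel based at $(x,t)$, and let $\mathcal N_{x,t}(\tau)$ be its Nash entropy, which is nonincreasing in $\tau$. Recall that $R \geq 0$ on an ancient solution. We use the following results of Bamler \cite[Sections 3, 5, 7, 8]{Ba}; see \cite{Ba2} for the noncompact case.
\begin{itemize}
\item[(i)] There is a point $x_\tau$, called a center, with $\int d(x_\tau,\cdot)^2\,d\nu_\tau \leq H_n\tau$, where $H_n$ depends only on $n$.
\item[(ii)] $\mathcal N_{x,t}(2\tau) \geq \mathcal N_{x_\tau,t-\tau}(\tau)-C(n)$.
\item[(iii)] $K(x,t;\cdot,t-\tau) \leq C(n)\,\tau^{-\frac n2}e^{-\mathcal N_{x,t}(\tau)}$.
\item[(iv)] $\mathrm{vol}\,B_{g(t)}(x,\sqrt\tau) \leq C(n)\,\tau^{\frac n2}e^{\mathcal N_{x,t}(\tau)}$.
\end{itemize}

\begin{proposition}
\label{core}
At each time, every point of $M$ lies within distance $C$ of the exterior. In particular, the flow has bounded geometry. Moreover, $M$ is orientable.
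\end{proposition}

\textbf{Proof.}
Let $Z(\tau) = \int z\,d\nu_\tau$ and $s=t-\tau$. For $t' \in [s,t]$, the function
\[\big(1-e^{-\frac{z-z_0}{4}}-e^{-\frac z4-\frac{t'-s}{8}+\frac{\tau}{16}}\big)_+\]
is a subsolution of the heat equation on $M$. At time $s$ it vanishes unless $z>\frac\tau4$. Hence $Z(\tau) \geq \frac\tau8-C$ if $z(x,t) \geq z_0+4$. Since the heat equation preserves Lipschitz bounds, we obtain for every $x$
\begin{equation}
\label{drift}
Z(\tau) \geq \tfrac\tau8-C-2\,d_{g(t)}(x,\{z \geq z_0+4\}).
\end{equation}
If $\tau$ is large depending on $x$, it follows that $z(x_\tau) \geq \frac{\tau}{16}$. The ball of radius $\sqrt\tau$ around $x_\tau$ then has volume at least $c\tau^{\frac n2}$. By (iv), (ii), and monotonicity, $\mathcal N_{x,t} \geq -C$ at all scales, uniformly in $(x,t)$. By (iii), $K \leq C\tau^{-\frac n2}$.

Suppose that $Z(\tau) = 10\sqrt{H_n\tau}$ for some large $\tau$. Then the ball of radius $\sqrt{2H_n\tau}$ around $x_\tau$ lies in the exterior, and $z \leq C\sqrt\tau$ on it. Its volume is at most $C\tau^{\frac k2+\frac m4}$, while its $\nu_\tau$-measure is at least $\frac12$. This gives $\frac12 \leq C\tau^{-\frac m4}$, which fails for $\tau \geq \tau_0$, where $\tau_0$ is uniform. By (\ref{drift}) and continuity, $Z(\tau_0)>10\sqrt{H_n\tau_0}$. So $x_{\tau_0}$ lies in the exterior. As the curvature is bounded, $x_{\tau_0}$ has bounded distance from $x$, and the metrics at times $t-\tau_0$ and $t$ are uniformly equivalent. This proves the first statement.

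The exterior is simply connected. If $M$ had a connected double cover, we could apply the first statement to the cover, with one lift of the exterior. The other lift contains points arbitrarily far from it, which is a contradiction. \\

\begin{lemma}
\label{decay}
Let $0<c \leq \frac14$. If $v$ is a bounded subsolution of the heat equation and $v \leq e^{-cz}$ at time $s$, then $v \leq Ce^{-c'(t-s)}e^{-cz}$ for $t \geq s$, where $c'>0$.
\end{lemma}

\textbf{Proof.}
By (\ref{drift}), Proposition \ref{core}, and (i), we have $v(\cdot,s+\tau) \leq \epsilon(\tau)$ for a bounded function $\epsilon$ which is independent of $s$ and tends to $0$. We may take $\epsilon(0)=1$. In the exterior, $\Box e^{-cz} \geq \frac c2e^{-cz}$. The maximum principle gives
\[v(\cdot,s+\tau) \leq e^{-c(z-z_0)}\sup_{0 \leq \sigma \leq \tau}e^{-\frac c2(\tau-\sigma)}\epsilon(\sigma).\]
For some fixed $\tau$, the right side is at most $\frac12e^{-cz}$. The assertion follows by iteration. \\

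\begin{proposition}
\label{u}
There is a solution of $\Box u=0$ with $u = z+t+O(e^{-cz})$. It satisfies $|\nabla u| \leq 1$. If we put
\[E = \Ric-\nabla^2u, \qquad Q = \Delta u+|\nabla u|^2-1, \qquad P = \tr E-Q,\]
then $\Box P = 2|E|^2$ and $Q^2 \leq P$. Moreover, $|E|+P \leq Ce^{-cz}$.
\end{proposition}

\textbf{Proof.}
Smooth $z$ near $\{z=z_0\}$. Then $\Box(z+t) = O(e^{-cz})$, so Lemma \ref{decay} and Duhamel's formula give $u$. Interior estimates control its derivatives. For $\sigma \in \R$, the function
\[P_\sigma = R-2\sigma\Delta u+\sigma^2(1-|\nabla u|^2)\]
satisfies $\Box P_\sigma = 2|\Ric-\sigma\nabla^2u|^2$; this is a forward version of a computation of Perelman \cite{P}. On the model, $P_\sigma = (1-\sigma)^2\bar R$. Thus $P_\sigma \geq -C(\sigma)e^{-cz}$, and Lemma \ref{decay} with $s \to -\infty$ gives $P_\sigma \geq 0$. Since
\[P_\sigma = P-2(\sigma-1)Q+(\sigma-1)^2(1-|\nabla u|^2),\]
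the assertions follow. \\

\begin{proposition}
\label{y}
There is a $1$-Lipschitz solution $y: M \to \R^{k-1}$ of $\Box y=0$ such that $y = \xi+O(e^{-cz})$ in the exterior.
\end{proposition}

\textbf{Proof.}
Let $T$ be large and $s=-T$. Choose a $1$-Lipschitz self-map $\varpi$ of $\R^{k-1}$ with uniformly bounded Hessian, such that $|\varpi| \leq 2T$ and $\varpi(\xi)=\xi$ for $|\xi| \leq T$. Let $\varpi_t$ be its Euclidean heat evolution from time $s$. Let $y^T$ solve the heat equation on $M$, starting from $\varpi(\xi)$ cut off to zero near $\{z=z_0\}$.

The norm of the gradient of a solution of the heat equation is a subsolution. By Lemma \ref{decay}, the Lipschitz constant of $y^T$ is at most $1+CTe^{-c'(t-s)}$. This bounds the normal derivative of $y^T-\varpi_t(\xi)$ along $\{z=z_0\}$. The maximum principle with Neumann boundary condition now gives
\[|y^T-\varpi_t(\xi)| \leq Ce^{-cz}\big(1+Te^{-c'(t-s)}\big)\]
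in the exterior, after decreasing $c$ and $c'$. We let $T \to \infty$.

\section{Construction of a comparison map}
\label{map}

We consider maps $\Phi = (\varphi,y): M \to \Bry \times \R^{k-1}$ satisfying
\begin{equation}
\label{hmhf}
\partial_t\Phi = \Delta\Phi-\nabla f(\varphi).
\end{equation}
This is the harmonic map heat flow into the model Ricci flow, written in the frame in which the soliton is stationary. Put $\Gamma = \nabla d\Phi$, $\bA = d\Phi\,d\Phi^*$, and $\bB = I-\bA$. Let $B$ be the block of $\bB$ tangent to $\Bry$, and let $b = \frac1N\tr B$. Bochner's formula gives
\begin{equation}
\label{bochner}
\Box\bB^{pq} = 2\langle \Gamma^p,\Gamma^q\rangle+\big(\bA\,\overline{\Rm}(B)+\overline{\Rm}(B)\,\bA\big)^{pq}.
\end{equation}
If $\bB \geq 0$, then $\overline{\Rm}(B) \geq 0$, and $\bA$ fixes each null vector of $\bB$. The tensor maximum principle therefore preserves $\bB \geq 0$, as in \cite{LT}. Since both flows have bounded geometry, a $1$-Lipschitz initial map gives a $1$-Lipschitz solution for all later times, with uniform interior estimates for all derivatives. The same holds for a rescaled target.

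Functions on $\Bry$, such as $f$ and $W$, are pulled back to $M$ by $\varphi$. For $G=G(f)$ we have
\begin{equation}
\label{chain}
\Box G = \cA G+G'\langle \overline{\Ric},B\rangle+G''B(\nabla f,\nabla f).
\end{equation}
In particular, the function $w := f+t-u$ satisfies $\Box w = \langle \overline{\Ric},B\rangle$.

\begin{proposition}
\label{existence}
Let $y$ be as in Proposition \ref{y}. There is a $1$-Lipschitz ancient solution $\Phi = (\varphi,y)$ of (\ref{hmhf}) with $w \geq 0$. On each sphere $\{z=\text{const},\,\xi=\text{const}\}$ in the exterior, the angular part of $\varphi$ has degree one.
\end{proposition}

\textbf{Proof.}
Let $\varepsilon>0$ be small, $\Lambda = 1+\varepsilon$, $\gamma = (1-\varepsilon^4)\Lambda^{-1}$, and $s=-\varepsilon^{-3}$. For the moment, regard $r$ as a function of the distance $d$ from the tip. Define $D(d)$ by $r(D)=\gamma r(d)$. The asymptotics of $r$ imply $D = \gamma^2d+O(\varepsilon\log d)$ and $\frac{\partial D}{\partial d} = \gamma^2+O(d^{-1})$. Hence, for a suitable $d_1 = C\varepsilon^{-1}$, the radial map
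\[d \mapsto \min\{D(d),\gamma(d-d_1)_+\}\]
is a $\gamma$-Lipschitz self-map of $\Bry$. It agrees with $D$ for $d \geq C\varepsilon^{-2}$. There, it sends the level $f$ to the level $\gamma^2f+O(\varepsilon\log f)$.

Using $\psi_s$, we regard this as a map $\varphi_\varepsilon: (M,g(s)) \to \Bry$ which sends the core to the tip. Where it is nonconstant, the errors in Theorem \ref{BL} and Proposition \ref{y} are $O(e^{-c/\varepsilon})$. So $(\varphi_\varepsilon,(1-\varepsilon^4)y)$ is $1$-Lipschitz into $(\Bry,\Lambda^2\bar g) \times \R^{k-1}$. We evolve it by the flow (\ref{hmhf}) for this target, whose drift is $\Lambda^{-2}\nabla f$.

The function $w_\varepsilon = \Lambda^2f\circ\varphi_\varepsilon+t-u$ is a supersolution of the heat equation. At time $s$,
\[w_\varepsilon \geq -C(\varepsilon\log z+\varepsilon^4z)-C\varepsilon^{-2}1_{\{z \leq C\varepsilon^{-2}\}}.\]
Proposition \ref{u} gives $\int z\,d\nu_\tau \leq z(x,t)+\tau+C$. Using Jensen's inequality and Lemma \ref{decay}, we obtain
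\[w_\varepsilon \geq -C\big(\varepsilon\log(z+\varepsilon^{-3})+\varepsilon^4z\big)-C\varepsilon^{-2}\min\{1,e^{C\varepsilon^{-2}-c(t-s)}\}\]
for $t \geq s$. Thus $\liminf_{\varepsilon \to 0}w_\varepsilon \geq 0$ locally uniformly.

Fix an exterior sphere at some time, and follow it backward in time keeping $z+t$ and $\xi$ constant. For small $\varepsilon$, the last estimate gives $w_\varepsilon \geq -\frac z2$ on this family of spheres, all the way to time $s$. So $\varphi_\varepsilon$ avoids the tip on each of them, and its angular part has degree one. By the Lipschitz bound, each sphere contains a point where $r\circ\varphi_\varepsilon \leq 2r(z)$. The maps $\varphi_\varepsilon$ are therefore locally bounded, and we can pass to a limit. \\

We measure the defect of $\Phi$ by $H := \tr\bB+w \geq 0$. We also put
\[D_t = \partial_t+\nabla_{\nabla u}, \qquad V = D_t\Phi.\]
Let $J$ denote the Jacobian of $\Phi$.

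\begin{proposition}
\label{asymp}
The map $\Phi$ is proper and has degree one, and $f-z$ is bounded. For every $\lambda<1$, the quantities $\bB$, $w$, $V$, and their derivatives are $O(e^{-\lambda f})$. For large $f$, we have $J>0$ and
\begin{equation}
\label{glaeser}
|\Gamma|^2 \leq Ce^{-cf}\tr\bB.
\end{equation}
\end{proposition}

\textbf{Proof.}
Consider an exterior sphere. The angular part of $\varphi$ has degree one and Jacobian at most $r(f)^{-m}$. So the average of $(r(z)/r(f))^m$ over the sphere is at least $1-Ce^{-cz}$. On the other hand, $w \geq 0$ gives $f \geq z-Ce^{-cz}$ pointwise. Since $f$ is Lipschitz and the sphere has polynomial volume, it follows that $w=O(e^{-cz})$ with a smaller $c$. By Proposition \ref{core}, $f-z$ is bounded on $M$ and $\Phi$ is proper. Counting preimages of a point with large $f$ shows that $\Phi$ has degree one.

By interpolation, $\Box w = \langle \overline{\Ric},B\rangle$ decays exponentially. As $\rho \geq cf^{-2}$, so does $B$. The Euclidean block of $\bB$ decays by Proposition \ref{y}. Since $\bB \geq 0$, the tensor $\bB$ decays exponentially, and so do its derivatives. In particular, $J>0$ for large $f$.

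The tensor $h = g-\Phi^*\bar g$ is nonnegative and has the same eigenvalues as $\bB$; here $\bar g$ includes the Euclidean factor. Where $\bB$ is small, $|\Gamma| \leq C|\nabla h|$. Glaeser's inequality for nonnegative functions gives
\begin{equation}
\label{glaeser2}
|\nabla h|^2(x) \leq C\,\|h\|_{C^2(B(x,1/2))}\,\tr h(x).
\end{equation}
This proves (\ref{glaeser}).

By (\ref{bochner}) and (\ref{glaeser}), $\Box\tr\bB \leq Cz^{-1}\tr\bB$ for large $z$. We compare with $Ce^{-\lambda z}+Ce^{-\frac c4(t-s)}e^{-cz}$ and let $s \to -\infty$. This gives $\tr\bB=O(e^{-\lambda z})$. The same barrier applies to $w$, and derivatives are estimated by interpolation. Finally, $V = \tr\Gamma-\bB\nabla f-d\Phi(\nabla w)$. \\

\begin{proposition}
\label{small}
If $\sup_M|\bB| \to 0$ as $t \to -\infty$, then $(M,g(t))$ is isometric to the model.
\end{proposition}

\textbf{Proof.}
We have $\bar R-2\alpha \geq \rho$. Therefore
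\[e^{\lambda f}\cA e^{-\lambda f}-2\alpha \geq (1-\lambda)\big((1+\lambda)W-1\big)+\rho.\]
If $\lambda<1$ is close to $1$, the right side is bounded below by a constant $c_0>0$. Fix $\eta>0$ small compared with $c_0$.

Where $\bB$ is small, $|\Gamma| \leq C|\nabla\bB|$. Moreover, $\overline{\Rm}(B,B) \leq \alpha|B|^2$. Hence, for $-t$ large, (\ref{bochner}) implies that $v=|\bB|^{1+\eta}$ satisfies $\Box v \leq 2(1+2\eta)\alpha v$. By (\ref{chain}) and the maximum principle, $v \leq Ce^{-\frac{c_0}{2}(t-s)}e^{-\lambda f}$ for $s \leq t$. Letting $s \to -\infty$ gives $\bB=0$. So $\Phi$ is an isometry for $-t$ large. The assertion follows from uniqueness for complete flows of bounded curvature \cite{CZ}.

\section{Integral estimates and proof of Theorem \ref{reduction}}
\label{integral}

Suppose that $(M,g(t))$ is not isometric to the model. By Proposition \ref{small}, there are points $(x_j,t_j)$ with $t_j \to -\infty$ at which $|\bB|$ is bounded below. At these points, $f$ is bounded. We translate $t$, $u$, and $y$ and pass to a limit. \textbf{From now on, we assume that the flow is defined for all $t \in \R$, that the conclusions of Sections \ref{structure} and \ref{map} hold, and that $\bB$ does not vanish identically.}

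Let $\Div_uX = \Div X+\langle \nabla u,X\rangle$, $\Delta_u = \Div_u\nabla$, and $d\mu = e^{u-t}\,d\mathrm{vol}$. Then $\Box = D_t-\Delta_u$, and
\begin{equation}
\label{measure}
\frac{d}{dt}\int_MF\,d\mu = \int_M(D_tF-PF)\,d\mu = \int_M(\Box F-PF)\,d\mu.
\end{equation}
The core is noncompact when $k>1$, so we average with a slowly varying weight, as is customary for extended dissipative systems \cite{GS}. For small $\delta>0$, let
\[\vartheta = e^{-\delta\sqrt{1+|y|^2+t^2}}, \qquad \av{F} = \int_\R\int_MF\,\vartheta\,d\mu\,dt.\]
We define
\[\omega = (1+f)^{-\frac52}e^{-\sqrt\delta f}, \qquad \cL = \av{\omega H} \in (0,\infty).\]
Below, constants are independent of $\delta$ and of the parameter $L$. The symbol $o(\cL)$ refers to the limit $\delta \to 0$ with $L$ fixed.

By (\ref{bochner}), $2|\Gamma|^2 \leq \Box\tr\bB$. We integrate this against a cutoff function for bounded $f$, and use (\ref{glaeser}) for large $f$. This gives
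\begin{equation}
\label{quadratic}
\av{(1+f)(|\Gamma|^2+H^2)} \leq C\cL.
\end{equation}

Let $G=G(f)$. Using (\ref{measure}), (\ref{chain}), and two integrations by parts, we obtain
\begin{equation}
\label{green}
\begin{split}
\av{G\,\Box F} &= \av{F\,\cA G}+\av{PFG}+O\big(\av{|F|(|G'|+|G''|)(b+|V|)}\big) \\
&\quad+O\big(\delta\av{|F|(|G|+|G'|)}\big).
\end{split}
\end{equation}
We will apply this only when $G$ has bounded support, or when Proposition \ref{asymp} rules out boundary terms. For large $L$, we use the convex cutoff function
\[\zeta = \zeta_L = (1-f/L)_+^3.\]
Finally, let $F_1 = \frac12\tr\bB-w$. By (\ref{bochner}),
\begin{equation}
\label{F1}
\Box F_1 = |\Gamma|^2-\overline{\Rm}(B,B).
\end{equation}

\begin{proposition}
\label{volume}
We have
\[\av{\zeta P} = \av{F_1\,\cA\zeta+\zeta'\langle \overline{\Ric},B\rangle+\zeta''B(\nabla f,\nabla f)}+O(L^{-1})\cL+o(\cL).\]
\end{proposition}

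\textbf{Proof.}
Regard $\Psi = \zeta\vartheta$ as a time-dependent function on the target, and let $\Xi = (\partial_t-\Delta-\nabla_{\nabla f})\Psi$. Then $\Box(\Psi\circ\Phi) = \Xi+\langle \bB,\nabla^2\Psi\rangle$. The spacetime integral of $\Xi e^f$ over the target vanishes. Since $\Phi$ has degree one, it follows that $\iint\Xi\,e^wJ\,d\mu\,dt=0$. Hence (\ref{measure}) gives
\[\av{\zeta P} = \iint\big(\Xi\,(1-e^wJ)+\langle \bB,\nabla^2\Psi\rangle\big)\,d\mu\,dt.\]
Here $\Xi = \vartheta\,(\cA\zeta+O(\delta)\zeta)$ and $\cA\zeta=O(L^{-1})$. Moreover,
\[1-e^wJ = F_1+O(H^2)+O(1_{\{J<0\}}).\]
A point with $J<0$ lies within bounded distance of a point with $J=0$, where $\tr\bB \geq 1$. As $\bB$ is Lipschitz, this gives $\av{1_{\{J<0\}}} \leq C\cL$. The assertion now follows from (\ref{quadratic}). \\

\begin{proposition}
\label{dissipation}
For each $Z$, we have $\av{1_{\{f \leq Z\}}(P+|E|^2+|V|^2)} = o(\cL)$. Consequently,
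\begin{equation}
\label{errors}
\av{H\,(\sqrt P+P+|E|+|V|)} = o(\cL).
\end{equation}
\end{proposition}

\textbf{Proof.}
By (\ref{green}), (\ref{F1}), and (\ref{quadratic}), $\av{F_1\cA\zeta} \leq C\cL+o(\cL)$. Since $\zeta' \leq 0$ and $\zeta'' \leq CL^{-2}$, Proposition \ref{volume} gives
\begin{equation}
\label{upper}
\av{\zeta_LP} \leq CL^{\frac12}\cL+o(\cL).
\end{equation}

We next bound the left side from below. Choose $c \leq \frac12$ with $b+|V|+P \leq Ce^{-cf}$, and fix a large number $f_1$. The function $G_0 = (1-e^{-c(f-f_1)})_+^2$ satisfies $\cA G_0 \leq -c^2e^{-c(f-f_1)}$ for $f>f_1$. Apply (\ref{green}) with $F=P$ and $G = G_0\zeta_{L/2}$. The left side is nonnegative. For $f_1$ large, the exponentially small errors are absorbed, and we obtain
\[\av{1_{\{f_1<f<f_1+1\}}P} \leq C(L^{-1}+\delta)\,\av{\zeta_LP}.\]
Now $P$ is a nonnegative supersolution, and each point of $\{f \leq Z\}$ lies within distance $C(Z)$ of $\{f=f_1+\frac12\}$. By the weak Harnack inequality and (\ref{upper}),
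\[\av{1_{\{f \leq Z\}}P} \leq C(Z)L^{-\frac12}\cL+o(\cL).\]
As $L$ is arbitrary, this proves the claim for $P$. The claim for $E$ follows by integrating $\Box P=2|E|^2$ against a cutoff function.

Since $P$ and $E$ decay exponentially, the Cauchy--Schwarz inequality gives (\ref{errors}) for the terms involving $P$ and $E$. To treat $V$, we use the identities
\begin{align*}
D_t\big(\tfrac12|d\Phi|^2\big) &= \langle E,\Phi^*\bar g\rangle+\Div_u(d\Phi^*V)-\langle V,V+\nabla f\rangle, \\
D_tw &= \langle V,\nabla f\rangle-Q.
\end{align*}
Their sum gives
\[|V|^2 = D_tF_1+\Div_u(d\Phi^*V)+P-\langle E,h\rangle.\]
We multiply by $\Psi=\zeta\vartheta$ and integrate. By (\ref{measure}) and (\ref{quadratic}), the first and last terms contribute $O(L^{-1})\cL+o(\cL)$. Up to an error of the same form, the second term contributes
\[-\iint\langle \nabla\Psi,V\rangle\,d\mu\,dt = -\av{\zeta P}+\iint\partial_t\Psi\,(1-e^wJ)\,d\mu\,dt = -\av{\zeta P}+o(\cL).\]
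Here we have used the degree of $\Phi$ as in Proposition \ref{volume}. Thus $\av{\zeta|V|^2} \leq CL^{-1}\cL+o(\cL)$. This proves the claim for $V$, and completes the proof of (\ref{errors}). \\

\begin{proposition}
\label{coercive}
If $\delta$ is small, then $\cL \leq C\av{|\Gamma|^2+b^2}$.
\end{proposition}

\textbf{Proof.}
Let $G_1 = (1+f)^{-\frac32}e^{-\sqrt\delta f}$. Since $2f\alpha \to 1$, we have
\[\cA G_1-2\alpha G_1 \geq \Big(\frac{1}{4f}+\frac{\sqrt\delta}{2}\Big)G_1\]
for large $f$. Moreover, $\cA e^{-f}-2\alpha e^{-f} \geq \rho e^{-f}>0$. So for a small fixed $\varepsilon$, the function $G = e^{-f}+\varepsilon G_1$ satisfies $\cA G-2\alpha G \geq c\omega+c\sqrt\delta\,G$.

We apply (\ref{green}) to $\tr\bB$ and then to $w$, using
\[\Box\tr\bB \leq 2|\Gamma|^2+2\alpha\tr\bB, \qquad \Box w \leq \alpha\tr\bB, \qquad \alpha G \leq C\omega.\]
The errors of order $\delta$ are absorbed by $c\sqrt\delta\,G$. In view of (\ref{errors}), we obtain
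\[\cL \leq C\av{|\Gamma|^2}+C\av{Hb}+o(\cL).\]
Finally, $\av{Hb}^2 \leq C\cL\av{b^2}$ by (\ref{quadratic}). \\

We now prove Theorem \ref{reduction}. Let $\Omega$ be the set of all $(x,t)$ such that $|\bB| \geq \varepsilon$ somewhere in $B_{g(t)}(x,1)$. Note that $f$ is bounded on $\Omega$. Outside $\Omega$, interpolation and (\ref{glaeser2}) give $|\Gamma|^2+b^2 \leq \eta\,\omega H$, where $\eta \to 0$ as $\varepsilon \to 0$. For small fixed $\varepsilon$, Proposition \ref{coercive} therefore gives $\cL \leq C\av{1_\Omega}$.

By Proposition \ref{dissipation} and Fubini's theorem, for each $j$ there is a point of $\Omega$ such that the integral of $P+|V|^2$ over its spacetime neighborhood of size $j$ is less than $\frac1j$. Passing to a limit, we obtain a flow with $P=0$ and $V=0$, and with $\bB \not\equiv 0$ at time $0$. It follows that $\Ric=\nabla^2u$, $R+|\nabla u|^2=1$, and $\Delta_uy=0$. The limit is thus a steady gradient soliton, and it inherits the asymptotics in Theorem \ref{BL}.

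Suppose that it is homothetic to $\Bry \times \R^{k-1}$, and consider the time $t=0$. Since $u$ is bounded below, it is the potential of the Bryant factor up to an additive constant. The asymptotics of $R$ show that the scale is $1$ and the constant is $0$. As $\langle \nabla u,\nabla y\rangle$ decays exponentially, $y$ is bounded on each copy of $\Bry$. By Brighton's Liouville theorem \cite{Bri}, bounded solutions of $\Delta_uv=0$ are constant. We apply this first to the derivatives of $y$ in the Euclidean directions, and then to $y$ minus its linear part. It follows that $y$ is an affine function of the Euclidean factor, and this function is an isometry because $\bB \to 0$ at infinity.

Hence, on each copy of $\Bry$, $\varphi$ is a surjective $1$-Lipschitz map with $f\circ\varphi \geq f$. Comparing volumes of sublevel sets of $f$ gives $B=0$, and therefore $\bB=0$. This is a contradiction. The proof of Theorem \ref{reduction} is complete.

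\section{A pointwise inequality and proof of Theorem \ref{main}}
\label{pointwise}

We keep the assumptions of Section \ref{integral}, and now suppose that $m \geq 6$. Let $\kappa$ be as in Proposition \ref{kappa}. We define $\chi = \frac N2(b-\frac14b^2)$ and
\begin{align*}
F &= (1-\kappa)\chi+\tfrac12(\tr\bB-\tr B)-w, \\
X &= -2\chi\nabla\kappa+\tfrac32b^2(\nabla f+\nabla u).
\end{align*}
In the formula for $X$, the gradients are taken on $M$. The term $b^2\nabla u$ is a nonlinear form of the spectral gap of steady solitons (cf. \cite{MW}). It is needed where $\varphi$ collapses a large region. Put $a=1-b \in [0,1]$.

\begin{lemma}
\label{kato}
We have $N^2|\nabla b|^2 \leq 2(1+Na)\,|\nabla d\varphi|^2$.
\end{lemma}

\textbf{Proof.}
Choose frames in which $d\varphi$ is diagonal, with singular values $\lambda_i \leq 1$. Then $N\nabla_jb = -2\sum_{i=1}^N\lambda_i\Gamma^i_{ij}$. By the Cauchy--Schwarz inequality,
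\[N^2(\nabla_jb)^2 \leq 2\Big(1+\sum_{i=1}^N\lambda_i^2\Big)\sum_{i=1}^N(2-\delta_{ij})(\Gamma^i_{ij})^2.\]
We sum over $j$ and use $\Gamma^i_{ij}=\Gamma^i_{ji}$. \\

\begin{lemma}
\label{elementary}
Let $s,a \in [0,1]$ and $q = \frac{1+7a}{4+7a}$. Then
\[\frac{9}{20}+\frac{13}{12}a+(1.92-1.03\,a)s^2 > \frac{9}{14}\,\frac{(1+s)^2}{\frac35+\frac25s^2}\,q.\]
\end{lemma}

\textbf{Proof.}
Since $s(s-\frac14)^2 \geq 0$, we have
\begin{align*}
280\Big[(\tfrac98+2s)(\tfrac35+\tfrac25s^2)-\tfrac{9}{14}(1+s)^2\Big] &= 9-24s-54s^2+224s^3 \\
&\geq 9-38s+58s^2>0.
\end{align*}
So the right side in the lemma is at most $(\frac98+2s)q$. Let $p = 1.92-1.03\,a$. After minimizing over $s$, it suffices to show that
\[p\,(\tfrac{9}{20}+\tfrac{13}{12}a-\tfrac98q)-q^2>0.\]
Multiplying the left side by $(4+7a)^2$ gives
\[(4+7a)\,p\,(\tfrac{27}{40}-\tfrac{47}{120}a+\tfrac{91}{12}a^2)-(1+7a)^2.\]
Since $(4+7a)p \geq 7.68+2.1\,a$, this is at least
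\begin{align*}
&(7.68+2.1\,a)(0.675-0.4\,a+7.5\,a^2)-(1+7a)^2 \\
&\qquad \geq 4.18-15.66\,a+7.76\,a^2+15.75\,a^3 \\
&\qquad \geq 4.18-18.68\,a+21.54\,a^2.
\end{align*}
In the last step we have used $a(a-\frac{7}{16})^2 \geq 0$. The final quadratic has negative discriminant. \\

\begin{proposition}
\label{positive}
We have $\Box F+\Div_uX \geq c\,(|\Gamma|^2+b^2)-Cb\,(|V|+\sqrt P)$.
\end{proposition}

\textbf{Proof.}
Write $e = \langle \overline{\Ric},B\rangle$ and $s=\sqrt W$. We have
\[\Delta_u\kappa = D_t\kappa-\Box\kappa, \qquad \Delta_uf = 1-e+D_tf, \qquad \Delta_uu = 1+Q.\]
Moreover, $|D_tf|+|D_t\kappa| \leq C|V|$, $|Q| \leq \sqrt P$, and $|\nabla f+\nabla u| \leq 1+s$. Up to an error $Cb(|V|+\sqrt P)$, the quantity $\Box F+\Div_uX$ is therefore bounded below by
\begin{equation}
\label{lower}
|\nabla^2y|^2+(1-\kappa)\Box\chi+\chi\,\Box\kappa-e+\tfrac32b^2(2-e)-3(1+s)\,b\,|\nabla b|.
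\end{equation}
By (\ref{bochner}), (\ref{chain}), and Proposition \ref{kappa},
\begin{align*}
\Box\chi &= (1-\tfrac b2)\big(|\nabla d\varphi|^2+e-\overline{\Rm}(B,B)\big)+\tfrac N4|\nabla b|^2, \\
\Box\kappa &\geq 2\alpha\kappa-\tfrac{7}{3N}\kappa e.
\end{align*}

We first estimate the terms without derivatives. The total coefficient of $e$ is nonpositive, so we may replace $e$ by $N\alpha b$. The terms which are linear in $b$ then cancel. By Corollary \ref{curv}, what remains is at least $b^2$ times
\[3-\tfrac32(1-\tfrac56W)(1-a)-(1-\tfrac{23}{36}W)\Big[(1-\kappa)(1+\tfrac a2)+\kappa(\tfrac98+\tfrac{7a}{24})\Big].\]
The expression in square brackets equals
\[\tfrac{21}{20}+\tfrac{5}{12}a+(\tfrac25-\kappa)(\tfrac{5a}{24}-\tfrac18) \leq \tfrac{21}{20}+\tfrac{5}{12}a+\tfrac{7}{180}aW.\]
Consequently, the terms without derivatives are at least
\[\Big(\tfrac{9}{20}+\tfrac{13}{12}a+(1.92-1.03\,a)s^2\Big)b^2.\]

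We next consider the gradient terms. By Lemma \ref{kato} and $N \geq 7$,
\[(1-\tfrac b2)|\nabla d\varphi|^2+\tfrac N4|\nabla b|^2 \geq \Big(\frac{49(1+a)}{4(1+7a)}+\frac74\Big)|\nabla b|^2 = \frac{7}{2q}|\nabla b|^2,\]
where $q$ is as in Lemma \ref{elementary}. Since $1-\kappa \geq \frac35+\frac25s^2$, we have
\[3(1+s)\,b\,|\nabla b| \leq (1-\kappa)\frac{7}{2q}|\nabla b|^2+\frac{9}{14}\,\frac{(1+s)^2}{\frac35+\frac25s^2}\,q\,b^2.\]
The inequality in Lemma \ref{elementary} is strict on a compact set. We can therefore run the last step while keeping a fixed fraction of the gradient terms in reserve. This shows that (\ref{lower}) is at least $c(|\Gamma|^2+b^2)$. \\

\begin{proposition}
\label{negative}
We have $\av{\zeta\,(\Box F+\Div_uX)} \leq CL^{-\frac12}\cL+o(\cL)$.
\end{proposition}

\textbf{Proof.}
Since $|X| \leq C(1+f)^{-2}b+Cb^2$, integration by parts gives
\[\av{\zeta\Div_uX} = O(L^{-\frac12})\cL+o(\cL).\]
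Next, $F = F_1-\frac12\kappa\tr B+O(b^2)$. By (\ref{green}), (\ref{quadratic}), and (\ref{errors}),
\[\av{\zeta\,\Box F} = \av{(F_1-\tfrac12\kappa\tr B)\,\cA\zeta}+O(L^{-1})\cL+o(\cL).\]
We evaluate $\av{F_1\cA\zeta}$ by Proposition \ref{volume}, noting that $\av{\zeta P}=o(\cL)$ by Proposition \ref{dissipation}. Since $\kappa\zeta'' \leq CL^{-\frac12}(1+f)^{-\frac52}$, we obtain
\begin{align*}
\av{\zeta\,\Box F} &= \av{|\zeta'|\big(\langle \overline{\Ric},B\rangle-\tfrac12\kappa\tr B\big)-\zeta''B(\nabla f,\nabla f)} \\
&\quad+O(L^{-\frac12})\cL+o(\cL).
\end{align*}
The first term on the right is nonpositive, because $B \geq 0$, $\kappa \geq 2\alpha$, and $\zeta$ is convex. \\

We now complete the proof of Theorem \ref{main}. Propositions \ref{positive} and \ref{negative}, together with (\ref{errors}), give
\[\av{\zeta\,(|\Gamma|^2+b^2)} \leq CL^{-\frac12}\cL+o(\cL).\]
Since $1-\zeta \leq 3f/L$, (\ref{quadratic}) allows us to remove the cutoff. Proposition \ref{coercive} then yields
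\[\cL \leq CL^{-\frac12}\cL+o(\cL).\]
We choose $L$ large and then $\delta$ small. This contradicts $\cL>0$. Hence the original solution is isometric to $\Bry^{n-k+1} \times \R^{k-1}$, and Theorem \ref{main} is proved.

\end{document}
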